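\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{Rigidity of Joinings for Smooth Time-Changes of General Nilflows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For almost every pair of nilflows, of arbitrary steps, we show that each ergodic joining between any two smooth time-changes is either the product measure or algebraic. Measurably isomorphic time-changes are therefore smoothly conjugate, by a map which is affine up to sliding along orbits. Distinct rescalings of a non-trivial time-change are disjoint, and all these time-changes satisfy Sarnak's M\"obius conjecture.
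\end{abstract}
\maketitle

\section{Introduction}

Parabolic flows, whose nearby orbits separate at a polynomial rate, tend to be \emph{rigid}: their measurable structure remembers the geometry they come from. The model is Ratner's work on horocycle flows. She proved that their ergodic joinings are algebraic \cite{Ra1}, and that this survives smooth time-changes \cite{Ra2,Ra3}. Nilflows form the other basic family of homogeneous parabolic flows. This paper proves the corresponding theorem for their time-changes.

\subsection{Time-changes and rigidity}
Cohomologous time-changes of a flow are isomorphic. The rigidity problem asks whether every isomorphism comes from a cohomology and an algebraic symmetry; it is singled out in \cite[\S1.1, \S2.1]{AFRU}. For nilflows some regularity is indispensable. They are loosely Kronecker \cite{ORW}, so any two of them become isomorphic after a measurable time-change.

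\subsection{Previous results on time-changes}
Ratner's isomorphism theorem has been extended to other unipotent flows by Tang \cite{Ta}, Artigiani, Flaminio and Ravotti \cite{AFR}, Lindenstrauss and Wei \cite{LW}, and Nguyen and Wei \cite{NW}. In these settings the generator lies in a copy of $\mathfrak{sl}_2$, which renormalizes the flow. Nilflows have no such structure.

Mixing of non-trivial time-changes within a dense class was proved for Heisenberg nilflows in \cite{AFU}, for quasi-Abelian filiform nilflows in \cite{Rav}, and for all ergodic non-toral nilflows by Avila, Forni, Ravotti and Ulcigrai \cite{AFRU}. Rates of mixing in the Heisenberg case are due to Forni and Kanigowski \cite{FK1}. The work closest to ours is \cite{FK2}. For the measure zero class of three-dimensional Heisenberg nilflows of bounded type, it proves the Ratner property, disjointness of powers and M\"obius disjointness, following the horocycle results of \cite{KLU,FF2}. It relies on renormalization, and its authors expect the Ratner property to require bounded type. We know of no earlier result on joinings or isomorphism rigidity of time-changes in higher step.

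\subsection{Main results}
Let $M=\Gamma\backslash G$ and $N=\Gamma'\backslash G'$ be compact nilmanifolds of step at least $2$, with nilflows generated by $X\in\g$ and $X'\in\g'$. We assume that $X,X'$ are \emph{typical} (Definition \ref{def:typical}). Typical vectors form a cone of full Lebesgue measure, which does not depend on the time-change. Let $\alpha\in C^\infty(M)$ and $\beta\in C^\infty(N)$ be positive and, without loss of generality, of mean one. We write $\phi^\alpha$ and $\psi^\beta$ for the flows of $X/\alpha$ and $X'/\beta$.

Suppose that $\cL\subset M\times N$ is a subnilmanifold on which the nilflow of $(X,X')$ is minimal, with Haar measure $\mu_\cL$, and that
\begin{equation}\label{eq:alg}
\alpha(x)-\beta(y)=(X,X')w\quad\text{on }\cL,\qquad\text{for some }w\in C^\infty(\cL).
\end{equation}
The image of $\alpha\mu_\cL$ under $\Xi(x,y)=(x,\psi^\beta_{w(x,y)}y)$ is then an ergodic joining of $\phi^\alpha$ and $\psi^\beta$. We call such joinings \emph{algebraic}.

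\begin{theorem}\label{thm:main}
If $X$ and $X'$ are typical, then for all smooth $\alpha,\beta$ every ergodic joining of $\phi^\alpha$ and $\psi^\beta$ is either the product measure or algebraic.
\end{theorem}

\begin{corollary}\label{cor:iso}
Every measurable factor map from $\phi^\alpha$ to $\psi^\beta$ agrees almost everywhere with $x\mapsto\psi^\beta_{w(x)}(\mathcal Ax)$, where $\mathcal A:M\to N$ is an affine surjection carrying $X$ to $X'$, the function $w$ is smooth, and $\alpha-\beta\circ\mathcal A=Xw$. In particular, measurable isomorphisms agree almost everywhere with $C^\infty$ diffeomorphisms.
\end{corollary}

Call $\alpha$ \emph{trivial} if $\alpha-1$ is a smooth coboundary, and \emph{reduced} if $Z\alpha$ is not a smooth coboundary for any central $Z\ne0$. Every non-trivial $\alpha$ is smoothly cohomologous to the pull-back of a reduced function on a quotient nilmanifold (\S\ref{sec:reduced}).

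\begin{theorem}\label{thm:finite}
If $X$ is typical and $\alpha$ is reduced, every ergodic joining of $\phi^\alpha$ with an arbitrary ergodic flow is either the product measure or a finite extension of that flow.
\end{theorem}

\begin{corollary}\label{cor:mob}
Let $X$ be typical. If $\alpha$ is non-trivial, the flows $(\phi^\alpha_{pt})$ and $(\phi^\alpha_{qt})$ are disjoint for all distinct $p,q>0$. For every smooth $\alpha$, every $f\in C(M)$, $x\in M$ and $t\in\R$, the sequence $f(\phi^\alpha_{nt}x)$ is orthogonal to the M\"obius function.
\end{corollary}

\subsection{Open problems}
Some arithmetic hypothesis is needed, since a Liouville toral factor can carry smooth time-changes which are measurably but not smoothly trivial. One of our conditions, Proposition \ref{prop:law}, is obtained by averaging over $X$, and we cannot check it for a given vector. It would be interesting to have an explicit condition, and to find the least regularity of $\alpha$ and $\beta$ for which Theorem \ref{thm:main} holds.

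\subsection{Strategy of the proof}
As in Ratner's work, we follow two nearby points of a joining. Their drift along the flow is an ergodic integral. Pointwise lower bounds for such integrals are unavailable in higher step, and we replace them by a law of large numbers for their squares, averaged over logarithmic scales.

We do not prove the Ratner property. Instead we let the drift become polynomially large and exclude this by Bessel's inequality. It follows that the drifts in the two coordinates agree to first order, which gives Theorem \ref{thm:finite}. It also shows that certain ergodic integrals along the two coordinates trace asymptotically the same paths. These paths force the joining to be equivariant under central translations, up to sliding along orbits.

Finally we use a Heisenberg triple $(X,Y,Z)$, as in \cite{AFRU}. A displacement along $Y$ is sheared along $Z$ at constant speed, so it records the time elapsed along the nilflow. Comparing the two records shows that the two nilflow times differ by a coboundary.

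\subsection{Structure of the paper}
Section \ref{sec:back} contains background and Section \ref{sec:growth} the estimates on ergodic integrals. Section \ref{sec:tools} proves the mixing statements we need. Drifts are compared in Section \ref{sec:drift}, central equivariance is proved in Section \ref{sec:center}, and the two times are compared in Section \ref{sec:clock}. Section \ref{sec:final} concludes.

\section{Background}\label{sec:back}

\subsection{Nilflows and time-changes}
Let $k$ be the step of $\g$, let $\fz$ be its center and $\g_j$ its descending central series, and put $G_j=\exp\g_j$. Let $\mu$ be the Haar probability measure on $M$. We take $X$ completely irrational, so that its flow is minimal and uniquely ergodic, and denote its centralizer by $\fc$. We write
\[
x_t=xe^{tX},\qquad S_tf(x)=\int_0^tf(x_r)\,dr,\qquad (f\circ g)(x)=f(xg).
\]
For $W\in\g$ put $W(t)=e^{-t\operatorname{ad}X}W$ and $|W|_T=\max_{|t|\le T}|W(t)|$. Then $(xe^W)_t=x_te^{W(t)}$. Since $W(t)$ is a polynomial, Markov's inequality gives
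\begin{equation}\label{eq:markov}
|[X,W(t)]|\le C|W|_T/T\qquad(|t|\le T).
\end{equation}
By minimality, an element of $\exp\fc$ with a fixed point acts trivially, and hence lies in $\Gamma\cap\exp\fz$.

The flow $\phi=\phi^\alpha$ is given by $\phi_{S_t\alpha(x)}(x)=x_t$. Its only invariant probability measure is $m=\alpha\mu$. Differentiating the definition shows that the Lipschitz constant of $\phi_u$ grows polynomially in $u$. So there is $b\in(0,1/2)$ such that, as $T\to\infty$,
\begin{equation}\label{eq:close}
\operatorname{dist}(x,\tilde x)\le T^{-1/3},\ |u|\le2T^b\quad\Longrightarrow\quad\operatorname{dist}(\phi_ux,\phi_u\tilde x)=o(1).
\end{equation}
If $\alpha-\alpha_0=Xu$ with $u$ smooth, then $x\mapsto\phi^{\alpha_0}_{u(x)}(x)$ smoothly conjugates $\phi^\alpha$ to $\phi^{\alpha_0}$. Such conjugacies take algebraic joinings to algebraic joinings.

\subsection{Ergodic integrals and coboundaries}
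Let $X^{Ab}\in\R^n$ be the frequency vector on the toral factor, and assume:
\begin{itemize}
\item[(D1)] $|l_0+\langle l,X^{Ab}\rangle|\ge c|l|^{-n-1}$ for all $l_0\in\mathbb Z$ and $l\in\mathbb Z^n\setminus\{0\}$.
\end{itemize}
Let $C_0^\infty$ be the space of smooth functions of zero mean. The equidistribution theorem of Green and Tao \cite{GT1} gives $\gamma\in(0,1)$, depending only on $M$, such that
\begin{equation}\label{eq:GT}
|S_tf(x)|\le C\|f\|_{C^1}|t|^{1-\gamma}\qquad(f\in C_0^\infty,\ x\in M,\ t\in\R).
\end{equation}

We write $\|f\|_*$ for a $C^r$ norm, with $r$ large and depending only on $M$. A \emph{bounded family} is a path $F(\sigma)\in C_0^\infty$ with $\|F(\sigma)\|_*+\|\partial_\sigma F(\sigma)\|_*\le C$. The identity
\begin{equation}\label{eq:freeze}
\int_t^{t+\ell}F\big(\tfrac rT\big)(x_r)\,dr=S_\ell F\big(\tfrac tT\big)(x_t)+\frac1T\int_0^\ell(S_\ell-S_r)\,\partial_\sigma F\big(\tfrac{t+r}T\big)(x_t)\,dr
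\end{equation}
extends uniform bounds on ergodic integrals to bounded families, for $\ell\le CT$. Applying this to the remainder in Taylor's formula gives, for $|W|_T\le1$ and $0\le t\le CT$,
\begin{equation}\label{eq:drift}
S_t\alpha(xe^W)-S_t\alpha(x)=\int_0^t(W(r)\alpha)(x_r)\,dr+O(|W|_T^2T^{1-\gamma}).
\end{equation}

The functions of zero mean in $L^2(\mu)$ split orthogonally into $G$-invariant spaces $H_{j,v}$. Here $1\le j\le k$, the form $v\neq0$ runs over a lattice in $(\g_j/\g_{j+1})^*$, and $H_{j,v}$ consists of the functions on which $e^Z\in G_j$ acts by $e^{2\pi iv(Z)}$. Smooth functions of zero mean at level $j=1$ are smooth coboundaries, by (D1).

For $j\ge2$, condition (D1) provides a unit vector $Y\in\g_{j-1}$ with $|v([X,Y])|\ge c|v|^{-C}$. On $H_{j,v}$ we have
\[
Y(f\circ e^{tX})=\big(Yf-2\pi it\,v([X,Y])f\big)\circ e^{tX}.
\]
Let $f^\perp$ be the part of $f$ at levels $j\ge2$. Integration by parts shows that $\langle f^\perp\circ e^{tX},g^\perp\rangle$ decays faster than any power of $t$, with constants controlled by Sobolev norms. Define
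\[
\Sigma(f,g)=\int_\R\langle f^\perp\circ e^{tX},g^\perp\rangle\,dt,\qquad[f]=\Sigma(f,f)^{1/2}.
\]
The form $\Sigma$ is positive semi-definite and invariant under $\exp\fc$, and orthogonal subrepresentations are orthogonal for $\Sigma$.

Let $\fr=\{W:[W,\g]\subset\g_3\}$. This is a rational ideal containing $\g_2+\fz$. By the Jacobi identity, $[\fr,\g_j]\subset\g_{j+2}$.

\begin{lemma}\label{lem:cob}
Let $f\in C_0^\infty$.
\begin{itemize}
\item[(i)] $[f]=0$ if and only if $f$ is a smooth coboundary.
\item[(ii)] If $[Wf]=0$ for some non-zero $W\in\fc\cap\fr$, then $[Zf]=0$ for some non-zero $Z\in\fz$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the following facts from \cite[\S\S1--3]{FF1}. A smooth function annihilated by all $X$-invariant distributions is a smooth coboundary. An irreducible $\pi\subset H_{j,v}$, $j\ge2$, is induced from a representation $(\pi_0,H_0)$ of the ideal $\{W:v([W,Y])=0\}$. In the resulting model $L^2(\R,H_0)$, we have $X=d/dt$, an element $W$ of the ideal acts by $\pi_0(W(-t))$, and the smooth vectors are the Schwartz functions with values in the smooth vectors of $\pi_0$.

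Put $\xi_\pi=\int f_\pi(t)\,dt$. Then $[f_\pi]=\|\xi_\pi\|$. If $\xi_\pi=0$, then $f_\pi$ has a Schwartz primitive. If this holds for all $\pi$, every invariant distribution vanishes on $f$. The converse is clear, and (i) follows.

In (ii), $W$ lies in the ideal and $\pi_0(W)\xi_\pi=0$. If $\xi_\pi\neq0$, multiplying it by a scalar bump function gives a non-zero $W$-invariant vector of $\pi$. By the Mautner phenomenon \cite{Mo}, this vector is invariant under the ideal generated by $W$. By irreducibility that ideal acts trivially in $\pi$. It contains some central $Z\neq0$, independent of $\pi$, and then $[Zf]=0$.
\end{proof}

\subsection{Reduced time-changes}\label{sec:reduced}
Suppose that $[Z\alpha]=0$ for a central $Z\ne0$. Expanding in the characters of the central torus, we see that $\alpha$ is smoothly cohomologous to its average over the closure of $\exp\R Z$ in that torus. We pass to the quotient and repeat. After finitely many central toral quotients we reach either a point, in which case $\alpha$ is trivial, or a nilmanifold $\bar M$ of step at least $2$ with a reduced function.

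Let $\alpha$ be reduced. The subalgebra $\fs=\{U\in\fc:[U\alpha]=0\}$ contains $X$, and $\fs\cap\fr=0$ by Lemma \ref{lem:cob}. Hence $\fs$ is Abelian and $\exp\fs$ acts freely on $M$. Fix a complement $\fm\supset\fr$ of $\fs$ in $\g$, and put $\fa=\fm\cap\fc$. Then $[V\alpha]\asymp|V|$ on $\fa$. For $W\in\fm$, \eqref{eq:markov} shows that $W(t)$ is within $C|W|_T/T$ of $\fa$ when $|t|\le T$. Therefore, for large $T$,
\begin{equation}\label{eq:nondeg}
\frac1T\int_0^T[W(t)\alpha]^2\,dt\asymp|W|_T^2\qquad(W\in\fm).
\end{equation}
For $U\in\fs$ the function $U\alpha$ is a smooth coboundary, so for all $x,t,u$,
\begin{equation}\label{eq:sym}
|S_t\alpha(xe^U)-S_t\alpha(x)|\le C|U|,\qquad\operatorname{dist}(\phi_u(xe^U),\phi_ux)\le C|U|.
\end{equation}

\section{Growth of ergodic integrals}\label{sec:growth}

\subsection{A law of large numbers across scales}
The next statement resembles the quadratic strong law for martingales. Its proof rests on the classical fourth moment computation for frequencies on a parabola.

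\begin{proposition}\label{prop:law}
For almost every $X$ the following holds. For $\mu$-almost every $x$ and all $f\in C_0^\infty$,
\[
Q_T(f,x):=\frac1{\log T}\int_1^T|S_\ell f(x)|^2\,\frac{d\ell}{\ell^2}\longrightarrow[f]^2 .
\]
Moreover, $\sup_{T\ge e}\sup_{\|f\|_*\le1}Q_T(f,\cdot)$ is integrable.
\end{proposition}

\begin{proof}
Let $\chi\geq0$ be a smooth cutoff on $\g$, and let $\E$ denote integration against $\chi(X)\,dX\,d\mu(x)$.

\emph{Four-point estimate.} Let $j\ge2$, and let $f_1,\dots,f_4$ be smooth $G_{j+1}$-invariant functions with characters $v_i$, possibly zero, under $G_j$. Take $Y\in\g_{j-1}$. The numbers $\delta_i=v_i([X,Y])$ are constant on each line $X+\R Y$. Moving $x$ along $Y$ differentiates $f_i(xe^{tX})$ in the direction $Y-t[X,Y]$. Moving $X$ along $Y$ differentiates it in the direction $tY-\frac12t^2[X,Y]$. We integrate by parts repeatedly in either variable. On each line, the integral of $\chi\prod_if_i(xe^{t_iX})$ is then bounded, for every $p$, by
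\begin{equation}\label{eq:four}
C_p\Big(1+\Big|\sum\delta_it_i\Big|+\frac{|\sum\delta_it_i^2|}{1+\max|t_i|}\Big)^{-p}.
\end{equation}

\emph{One space.} Let $f\in H_{j,v}$, and let $\chi$ be supported where $\delta=v([X,Y])\neq0$. Apply \eqref{eq:four} to $(f,\bar f,\bar f,f)$, after translating the times so that $t_1=0$. Put $u=t_2-t_1$, $u'=t_3-t_1$ and $h=t_1-t_2-t_3+t_4$. The two sums are $\delta h$ and $\delta(2uu'+h(2u+2u'+h))$. The four-point correlation is therefore at most
\[
C_p\big(1+|h|+\min(|u|,|u'|)\big)^{-p}.
\]
In particular $\E|S_\ell f|^4\le C\ell^2$.

Write $|S_\ell f|^2=A_\ell+B_\ell$, where $A_\ell$ is the part of the double integral with $|t_1-t_2|\le\ell^\eps$. Fix $\eps$ small in terms of $\gamma$. If $X$ satisfies (D1), then \eqref{eq:GT}, applied to $f\cdot(\bar f\circ e^{uX})$ minus its mean, gives $A_\ell=\ell[f]^2+O(\ell^{1-\gamma/2})$ uniformly in $x$. For $1\le\ell\le\ell'$, the four-point bound gives
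\[
|\E B_\ell B_{\ell'}|\le C(\ell^2+\ell').
\]
The two terms come from the regions $|u'|\le|u|$ and $|u'|>|u|$. Hence $(\log T)^{-1}\int_1^TB_\ell\,\ell^{-2}d\ell$ has second moment $O(1/\log T)$. This is summable along $\log T=i^2$, and positivity of $|S_\ell f|^2$ handles the intermediate $T$. We obtain almost sure convergence of $Q_T(f,x)$, together with a moment bound for its supremum. Polarization treats products of two functions in the same space.

\emph{Two spaces.} Let $f\in H_{j,v}$ and $g\in H_{j',v'}$ lie in different spaces, with $j\ge j'\ge2$. Put $\delta'=v'([X,Y])$ if $j'=j$, and $\delta'=0$ otherwise. Near a completely irrational $X$ we can choose $Y$ and $\chi$ so that $\delta\ne0$ and $\delta\neq\delta'$, and also $\delta'\neq0$ if $j'=j$. We take the support of $\chi$ small enough for the fourth moment bound to hold for $g$ as well.

Apply \eqref{eq:four} to $(f,\bar g,\bar f,g)$, with $t_1,t_2\in[0,\ell]$ and $t_3,t_4\in[0,\ell']$. The equations $\delta t_3=\delta't_4$ and $\delta t_3^2=\delta't_4^2$ force $t_3=0$, and also $t_4=0$ when $\delta'\ne0$. By homogeneity, the correlation is $O(t_3^{-p})$ for $t_3\ge C\ell$. The region $t_3\le C\ell$ is bounded by H\"older's inequality and the fourth moment bounds. Thus
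\[
\big|\E\,S_\ell f\,\overline{S_\ell g}\;\overline{S_{\ell'}f}\,S_{\ell'}g\big|\le C(\ell^{3/2}\ell'^{1/2}+\ell').
\]
As before, the logarithmic averages of $S_\ell f\,\overline{S_\ell g}/\ell$ tend to $0$ almost surely. The intermediate $T$ are now handled by Cauchy--Schwarz.

\emph{All functions.} Take an orthonormal basis $(e_i)$ of eigenfunctions of a left-invariant Laplacian, each in some $H_{j,v}$. Both $|v|$ and the $C^r$ norms of $e_i$ grow polynomially in $i$. The ergodic integrals of the $e_i$ at level $1$ are bounded, polynomially in $i$.

A bounded set of vectors satisfying (D1) with fixed $c$ is covered by polynomially many cutoffs on which $|\delta|\ge c'|v|^{-C}$. So the constants in the one-space estimate are polynomial in $i$. By Borel--Cantelli, for almost every $X$ we have $\int\sup_TQ_T(e_i,x)\,d\mu\le C(X)i^C$ for all $i$. Since $Q_T^{1/2}$ is a seminorm and the coefficients of smooth functions decay rapidly, the maximal bound follows. It extends the convergence from finite sums to all of $C_0^\infty$.
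\end{proof}

We need one more condition.
\begin{itemize}
\item[(D2)] If $\xi\ne0$ belongs to the lattice of the torus $\Gamma\backslash G/\exp\fr$ and lies within distance $1$ of $\R X$ in $\g/\fr$, then $|[X,\xi]|\ge c|\xi|^{-21/20}$ in $\g_2/\g_3$.
\end{itemize}
This holds almost everywhere. Indeed, the map $X\mapsto[X,\xi]$ kills $\xi$ and has norm comparable to $|\xi|$. Let $n'=\dim\g/\fr$. In a compact annulus of $\g/\fr$, the vectors $X$ which violate the inequality for $\xi$, with $c=1$, have measure $O(|\xi|^{-n'-1/20})$. This is summable.

\begin{definition}\label{def:typical}
The vector $X$ is \emph{typical} if some positive multiple of it has the following property. In every quotient of $G$ by a rational ideal, and for every finite index subgroup of the image of $\Gamma$, its image satisfies (D1), (D2) and Proposition \ref{prop:law}, and its frequency vector is not an eigenvector of a non-scalar rational matrix.
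\end{definition}

These are countably many conditions of full measure. The consequences we use are unaffected by rescaling $X$. From now on $X$ is typical.

Let $J\subset(0,1)$ be a closed interval with rational endpoints. For functions of $\ell\ge0$ define
\[
\|h\|_{T,J}^2=\frac1{|J|}\int_J|h(T^u)|^2\,T^{-u}\,du .
\]
We use this seminorm for the paths $f^x(\ell)=S_\ell f(x)$ and $\nabla_t\Delta(\ell)=\Delta(t+\ell)-\Delta(t)$.

\begin{lemma}\label{lem:reg}
For almost every $x$, all $\eps>0$ and all $J$, the following hold as $T\to\infty$.
\begin{itemize}
\item[(a)] $\sup_{\|f\|_*\le1}\sup_{0\le t\le T}|S_tf(x)|=o(T^{1/2+\eps})$.
\item[(b)] $\frac1T\int_0^{2T}\sup_{\|f\|_*\le1}\big|\|f^{x_t}\|_{T,J}-[f]\big|^2dt\to0$.
\item[(c)] $\frac1T\int_0^{2T}\sup_F\|\nabla_t\Delta_F-F(t/T)^{x_t}\|^2_{T,J}\,dt\to0$, where $F$ runs over bounded families with a given bound and $\Delta_F(t)=\int_0^tF(r/T)(x_r)\,dr$.
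\end{itemize}
Here $f$ has zero mean.
\end{lemma}

\begin{proof}
We have $\|S_tf\|_{L^2}\le C\|f\|_*\sqrt t$. By the Rademacher--Menshov inequality and expansion in the basis $(e_i)$, the function $\sup_\ell\sup_{\|f\|_*\le1}(1+\ell)^{-1/2-\eps}|S_\ell f|$ belongs to $L^2$. This gives (a). It also gives (c), by \eqref{eq:freeze} and Birkhoff's theorem, because $\ell/T\le T^{\max J-1}$.

Add one derivative to $\|\cdot\|_*$, so that its unit ball is precompact for the previous norm. Then Proposition \ref{prop:law} shows that $\sup_{\|f\|_*\le1}|\|f^x\|_{T,J}-[f]|$ tends to zero almost everywhere and is dominated in $L^2$. Birkhoff's theorem, applied to its supremum over $T\ge T_0$, gives (b).
\end{proof}

By Egorov's theorem, finitely many such limits can be made uniform on a set of almost full measure. We call such a set \emph{uniform}.

\subsection{Level sets}
A path with non-zero quadratic variation cannot remain small on a well-distributed set of times.

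\begin{lemma}\label{lem:basic}
Let $0<a<1/2$, $J\subset(2a,1)$ and $\tau,\rho\in(0,1)$. Let $J'$ contain $J$ in its interior, with $|J'|\le2|J|$. Suppose that $|\Delta|\le T^a$ on a set $E$, and let $E'\subset E\cap[0,T]$. Assume that for $t\in E'$ and $\ell\in T^J$ the set $E$ fills a proportion at least $\rho$ of $[t+(1+\tau)\ell,\,t+(1+2\tau)\ell]$. Then, as $T\to\infty$,
\[
\int_{E'}\|\nabla_t\Delta\|_{T,J}^2\,dt\le\frac{8\tau}\rho\int_0^{2T}\|\nabla_t\Delta\|^2_{T,J'}\,dt+o(T).
\]
\end{lemma}

\begin{proof}
Compare $\Delta(t+\ell)$ with the values of $\Delta$ on the part of $E$ in the given interval:
\[
|\nabla_t\Delta(\ell)|^2\le8T^{2a}+\frac2{\rho\tau}\int_\tau^{2\tau}|\nabla_{t+\ell}\Delta(\theta\ell)|^2\,d\theta .
\]
Divide by $\ell=T^u$, integrate in $t$ and average over $u\in J$. Use $1/\ell\le2\tau/(\theta\ell)$, and the fact that $\theta\ell\in T^{J'}$ for large $T$.
\end{proof}

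\begin{proposition}\label{prop:level}
Let $f\in C_0^\infty$ with $[f]>0$, and let $a<1/2$. For almost every $x$, the set $E=\{t\in[0,T]:|S_tf(x)|\le T^a\}$ has measure $o(T)$. In particular, if the ergodic integrals of a function in $C_0^\infty$ are bounded in probability, that function is a smooth coboundary.
\end{proposition}

\begin{proof}
We may assume $a>0$. Suppose that $|E|\ge\eta T$ along a sequence. Fix $\tau$ small, then $p$ large, and rational numbers $2a<u_0<\dots<u_p<1$. Let $h_i$ be the conditional expectation of $1_E$ on dyadic intervals of length about $T^{u_i}$. By orthogonality, along a subsequence some fixed $i$ satisfies $\|h_i-h_{i+1}\|_2^2\le T/p$. Let $J$ be the middle third of $[u_i,u_{i+1}]$.

Remove three sets from $E$:
\begin{itemize}
\item the points where $h_{i+1}<\eta/4$;
\item the points where the Hardy--Littlewood maximal function of $h_i-h_{i+1}$ exceeds $\tau\eta/100$;
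\item the points within $3T^{\max J}$ of an endpoint of their dyadic interval of level $i+1$.
\end{itemize}
If $p$ is large, the remaining set $E'$ has measure at least $\eta T/2$. On each interval in Lemma \ref{lem:basic}, the average of $1_E$ is the average of $h_i$ up to $o(1)$, and so is at least $\eta/8$. That lemma and Lemma \ref{lem:reg}(b) give $\eta[f]^2/2\le128\,\tau[f]^2/\eta$. This is false for small $\tau$. The last assertion follows by integrating in $x$ and using Lemma \ref{lem:cob}.
\end{proof}

\section{Tools from mixing}\label{sec:tools}

\subsection{Mixing via shearing}
We adapt the decoupling and shearing arguments of \cite{AFU,AFRU}.

\begin{proposition}\label{prop:mix}
If $\alpha$ is non-trivial, then $\phi^\alpha$ is mixing.
\end{proposition}

\begin{proof}
By \cite[Lemma 3.6 and Proposition 5.1]{AFRU}, a smooth $G_k$-invariant time-change is mixing as soon as its projection to $M/G_k$ is. Using Lemma \ref{lem:cob}(i), we may therefore assume that a component of $\alpha$ in some $H_{k,v}$ has non-zero seminorm. Choose $Y\in\g_{k-1}$ such that $Z=[X,Y]$ has $v(Z)\ne0$, and let $f=Z\alpha$. Then $[f\circ e^{zZ}-f\circ e^{z'Z}]>0$ for almost every $(z,z')$.

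We claim that for $a=1/2-\eps$, with $\eps>0$ small,
\begin{equation}\label{eq:small}
\mu\{|S_Tf|\le T^a\}\to0 .
\end{equation}
Suppose this set has measure at least $\eta$ along a sequence, and put $L=T^{1-\eps}$. By Cauchy--Schwarz, both $x$ and $x_t$ belong to it for a set of $(x,t)\in M\times[0,L]$ of probability at least $\eta^2/2$. For such pairs, the cocycle identity gives $|S_tf(x_T)-S_tf(x)|\le2T^a$.

Replace $x$ by $xe^{zY/T}$, with $z\in[0,1]$. This replaces $x_T$ by $x_Te^{-zZ}e^{zY/T}$. Since $|Y/T|_L=O(T^{-\eps})$, Lemma \ref{lem:reg}(a) and \eqref{eq:freeze} show that the factor $e^{zY/T}$ changes each integral by at most $T^a$, with probability $1-o(1)$. So
\[
|S_tf(x_Te^{-zZ})-S_tf(x)|\le4T^a
\]
with probability at least $\eta^2/3$ in $(x,t,z)$. Taking two independent values $z,z'$, we get
\[
|S_t(f\circ e^{-zZ}-f\circ e^{-z'Z})(x_T)|\le8T^a
\]
with probability at least $\eta^4/9$. Since $a/(1-\eps)<1/2$, this contradicts Proposition \ref{prop:level} and proves the claim.

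Now fix a small $\eps$, let $u\to\infty$, and define $t$ by $S_t\alpha(x)=u$. For $0\le z\le\sigma:=u^{-1/2+\eps}$, formula \eqref{eq:drift} gives
\[
\phi_u(xe^{zZ})=\phi_{-zS_tf(x)+o(1)}(x_te^{zZ}).
\]
With probability $1-o(1)$ we have $|t-u|\le u^{1/2+\eps}$, and hence, by \eqref{eq:GT}, \eqref{eq:small} and Lemma \ref{lem:reg}(a),
\[
u^{\eps/2}\le\sigma|S_tf(x)|\le u^{2\eps}.
\]
By \eqref{eq:close}, the curve $z\mapsto\phi_u(xe^{zZ})$ is then $o(1)$-close to a long orbit segment run at constant speed. It equidistributes by unique ergodicity. Since $\mu$ is invariant under $e^{zZ}$ and $\sigma\to0$, mixing follows.
\end{proof}

\subsection{Large time shifts}
In this subsection $\alpha$ is reduced and $f$ is smooth and real, with $\int f\,dm=0$.

\begin{lemma}\label{lem:pairs}
There are $0<\kappa<\kappa_0<1$ such that the following hold as $\ell\to\infty$.
\begin{itemize}
\item[(i)] For $F\in C(M\times M)$, the average $\frac1\ell\int_0^\ell F(\phi_ux,\phi_{u+D}x)\,du$ tends to $\int F\,d(m\otimes m)$, uniformly in $x$ and in $\log\ell\le|D|\le\ell^{\kappa_0}$.
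\item[(ii)] For every $\tilde x$ and almost every $x$,
\[
\sup_{|D|\le\ell^\kappa}\Big|\frac1\ell\int_0^\ell f(\phi_{u+D}x)f(\phi_u\tilde x)\,du\Big|\to0 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For (i), it suffices to take $F=f_1\otimes f_2$ smooth. The function $f_1\cdot(f_2\circ\phi_D)$ has $C^1$ norm polynomial in $D$. Apply \eqref{eq:GT}, after a change of the time variable, and then Proposition \ref{prop:mix}.

For (ii), fix a central $Z\neq0$ and $\eps$ with $4\eps<\min(\gamma,b\kappa_0,1/10)$, and put $\kappa=\eps/3$. Let $K$ be a uniform set for Lemma \ref{lem:reg}(a) and for Proposition \ref{prop:level}, applied to $Z\alpha$ with exponent $1/2-\eps/4$. Consider $x\in K$ and $\hat x=xe^{zZ}$, where $\ell^{-1/2+\eps}\le|z|\le\ell^{-1/2+2\eps}$. By \eqref{eq:drift},
\[
\phi_u\hat x=\phi_{-\Delta(u)}\big((\phi_ux)e^{zZ}\big),
\]
where $\ell^{\eps/2}\le|\Delta(u)|\le\ell^{3\eps}$ for all $u\le\ell$ outside a set of measure $o(\ell)$. Starting from each such $u$, apply \eqref{eq:close} and (i) on a time interval of length $\ell^b$, and then average over $u$. This shows that $u\mapsto f(\phi_{u+D}x)$ and $u\mapsto f(\phi_{u+\hat D}\hat x)$ have normalized inner product $o(1)$ on $[0,\ell]$, uniformly in $|D|,|\hat D|\le\ell^\kappa$.

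Let $E_\ell$ be the set of $x\in K$ for which the supremum in (ii) exceeds $\eta$. By Bessel's inequality, a $Z$-segment of length $\ell^{-1/2+2\eps}$ contains only $O(\eta^{-2})$ points of $E_\ell$ which are $\ell^{-1/2+\eps}$-separated. Hence $\mu(E_\ell)=O(\eta^{-2}\ell^{-\eps})$. Apply Borel--Cantelli along $\ell=(1+\eta)^i$. Then let $\eta\to0$ and $\mu(K)\to1$.
\end{proof}

\begin{proposition}\label{prop:isol}
Let $(\Omega,\nu,\Phi)$ be an ergodic extension of $(M,m,\phi)$, with factor map $\omega\mapsto x$, and let $g\in L^\infty(\nu)$ be real. For almost every $\omega$,
\[
\sup_{\log\ell\le|D|\le\ell^\kappa}\Big|\frac1\ell\int_0^\ell f(\phi_{u+D}x)\,g(\Phi_u\omega)\,du\Big|\to0 .
\]
\end{proposition}

\begin{proof}
Assume $|f|,|g|\le1$. The upper limit is invariant, so it is almost surely constant. Suppose it exceeds $2a>0$, and fix a small $\eta$ and a large $p$.

Choose successively $L_1<L_1'\ll L_2<L_2'\ll\dots\ll L_p<L_p'$, with $L_1$ large. We require that, with probability greater than $1-\eta$, the value $2a$ is reached for some $\ell\in[L_i,L_i']$. Along a typical orbit, a greedy choice covers a set of times of lower density at least $1-\eta$ by disjoint intervals, which we call $i$-intervals. Each has length in $[L_i,L_i']$ and comes with a shift $D$ reaching that value. Put $h_i(u)=\pm f(\phi_{u+D}x)$ on each $i$-interval, with the sign that makes the correlation positive, and $h_i=0$ elsewhere. The long time averages of $h_i(u)g(\Phi_u\omega)$ are then at least $a$.

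Let $i<j$, and let $F(x,\tilde x)$ be the maximum over $\ell\in[L_i,L_i']$ of the supremum in Lemma \ref{lem:pairs}(ii). This function is continuous, and $\int F\,d(m\otimes m)<\eta^2$ if $L_1$ is large. Consider an $i$-interval $I$ contained in a $j$-interval with shift $D'$. Moving $I$ by at most $\eta|I|$ changes averages by at most $2\eta$. Therefore
\[
\Big|\int_Ih_ih_j\Big|\le2\eta|I|+\eta^{-1}\int_IF(\phi_ux,\phi_{u+D'}x)\,du .
\]
Sum over $I$, and apply Lemma \ref{lem:pairs}(i) on each $j$-interval. If $L_j$ is large enough, the long time averages of $h_ih_j$ are at most $4\eta$ in absolute value. Cauchy--Schwarz for $\sum h_i$ now gives $p^2a^2\le p+4\eta p^2$. This is false for $\eta$ small and $p$ large.
\end{proof}

\section{Matching of drifts}\label{sec:drift}

Let $\alpha$ be reduced, and let $\nu$ be an ergodic joining, other than the product, of $\phi=\phi^\alpha$ with a flow $\psi$. Write $\Phi=\phi\times\psi$. We treat two settings together.
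\begin{itemize}
\item[(A)] The flow $\psi$ is an arbitrary ergodic flow.
\item[(B)] We have $\psi=\psi^\beta$, with $X'$ typical and $\beta$ reduced. Primes denote objects attached to $N$, we write $y_t=ye^{tX'}$, and $\gamma,b$ are chosen to work for both flows.
\end{itemize}
Points $\omega=(x,y)$ and $\tilde\omega=(\tilde x,\tilde y)$ are \emph{$r$-close} if both coordinates are within distance $r$. In (A) we require $\tilde y=y$ instead. For small $r$ we can write uniquely
\[
\tilde x=xe^We^U,\qquad\tilde y=ye^{W'}e^{U'},
\]
with small $W\in\fm$, $U\in\fs$, $W'\in\fm'$ and $U'\in\fs'$. In (A) we set $W'=U'=0$ and omit all terms involving $\beta$.

Fix $\eps>0$ with $4\eps<\min(\gamma,b\kappa,1/10)$, and fix $J\subset(1-\eps,1)$. We abbreviate $\|\cdot\|_{T,J}$ to $\|\cdot\|_T$.

\begin{proposition}\label{prop:match}
For every $\eta>0$ there are a set $K$ with $\nu(K)>1-\eta$ and numbers $r_0,T_0>0$ with the following property. If $\omega,\tilde\omega\in K$ are $r_0$-close, $T\ge T_0$, and
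\[
\delta:=\max(|W|_T,|W'|_T)\in[T^{-1/2+\eps},\,T^{-1/2+2\eps}],
\]
then
\[
\frac1T\int_0^T\big\|(W(t)\alpha)^{x_t}-(W'(t)\beta)^{y_t}\big\|_T^2\,dt\le\eta\delta^2 .
\]
\end{proposition}

\begin{proof}
Choose a smooth $f$ with $\int f\,dm=0$ and a bounded $g$, smooth in (B), such that $\int f\otimes g\,d\nu=1$. Let $K_0$ be a large set on which the Birkhoff averages of $f\otimes g$ and the limit in Proposition \ref{prop:isol} converge uniformly.

Fix a small $\tau$. Let $K_1$ consist of the points of $K_0$ whose forward orbit spends a proportion at least $1-\tau^2$ of every initial time interval in $K_0$. Define $K$ from $K_1$ in the same way, and require also that the coordinates lie in uniform sets for Lemma \ref{lem:reg}. By the maximal ergodic theorem, $\nu(K)$ can be made arbitrarily close to $1$.

For $t\in[0,2T]$ define $u,s,\tilde u$ by $u=S_t\alpha(x)=S_s\beta(y)$ and $\tilde u=S_s\beta(\tilde y)$. In (A) put $\tilde u=u$ and read $y_s$ as $\psi_uy$. Then $\Phi_u\omega=(x_t,y_s)$ and
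\[
\Phi_{\tilde u}\tilde\omega=\big(\phi_D(x_te^{W(t)}e^U),\ y_se^{W'(s)}e^{U'}\big),
\]
where
\[
D=\big(S_s\beta(\tilde y)-S_s\beta(y)\big)-\big(S_t\alpha(\tilde x)-S_t\alpha(x)\big).
\]
By \eqref{eq:drift}, \eqref{eq:sym} and Lemma \ref{lem:reg}(a), we have $|D|\le CT^{3\eps}$ and $|s-t|\le T^{1/2+\eps}$. Put
\[
\Delta(t)=\delta^{-1}\int_0^t\big((W'(r)\beta)(y_r)-(W(r)\alpha)(x_r)\big)\,dr .
\]
Using \eqref{eq:GT} to replace $s$ by $t$, we get
\begin{equation}\label{eq:D}
D=\delta\Delta(t)+O(1+\delta T^{1/2-\eps}).
\end{equation}

Let $E$ be the set of $t$ for which $\Phi_u\omega$ and $\Phi_{\tilde u}\tilde\omega$ both lie in $K_0$. For $t\in E$, consider the Birkhoff average of $f\otimes g$ of length $\ell=T^b$ at $\Phi_{\tilde u}\tilde\omega$. It equals $1+o(1)$. By \eqref{eq:close} and \eqref{eq:sym}, it is within $O(r_0)+o(1)$ of
\[
\frac1\ell\int_0^\ell f(\phi_{v+D}x_t)\,g(\psi_vy_s)\,dv .
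\]
Since $|D|\le\ell^\kappa$, Proposition \ref{prop:isol} forces $|D|<\log\ell$. By \eqref{eq:D}, $|\Delta|\le T^{1/2-\eps/2}$ on $E$.

Let $E'$ be the set of $t\le T$ for which both points lie in $K_1$. The maps $t\mapsto u$ and $t\mapsto\tilde u$ are uniformly bi-Lipschitz. Hence $|[0,T]\setminus E'|\le C\tau^2T$, and Lemma \ref{lem:basic} applies with $\rho=1/2$. By Lemma \ref{lem:reg}(b,c), both $\|\nabla_t\Delta\|_{T,J}$ and $\|\nabla_t\Delta\|_{T,J'}$ are bounded by a constant independent of $\tau$, up to an error tending to zero in mean square. Therefore
\[
\int_0^T\|\nabla_t\Delta\|_T^2\,dt\le C\tau T+o(T).
\]
Lemma \ref{lem:reg}(c) turns this into the assertion.
\end{proof}

\begin{corollary}\label{cor:bowen}
Take $\eta$ small, then $T_0$ large, and then $r_0$ small. Let $\omega,\tilde\omega\in K$ be $r_0$-close. In (A) we have $W=0$. In (B), the hypotheses of Proposition \ref{prop:match} imply $|W|_T\asymp|W'|_T$. Moreover, for all $T\ge T_0$,
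\begin{equation}\label{eq:bowen}
|W|_T\le T^{-1/2+3\eps/2}\quad\Longrightarrow\quad|W'|_T\le T^{-1/2+2\eps},
\end{equation}
and the same holds with $W$ and $W'$ exchanged.
\end{corollary}

\begin{proof}
Under the hypotheses of Proposition \ref{prop:match}, the triangle inequality, Lemma \ref{lem:reg}(b) and \eqref{eq:nondeg} show that both $|W|_T$ and $|W'|_T$ are at least $c\delta$. In (A) this is impossible.

The function $\delta(T)$ is continuous and non-decreasing. For small $r_0$ it lies below $T^{-1/2+2\eps}$ at $T_0$. In (A) it can never meet this curve, so $W=0$. In (B), if \eqref{eq:bowen} failed, it would meet the curve at some $T_1\in[T_0,T]$. Then $cT_1^{-1/2+2\eps}\le|W|_{T_1}\le T_1^{-1/2+3\eps/2}$, which is false for large $T_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Work in (A), and disintegrate $\nu$ into measures $\nu_y$ on $M$. We may assume that the points of $K$ are generic for products of continuous functions on $M$ with a countable dense family of bounded functions of $y$. By Corollary \ref{cor:bowen}, every fiber $K_y$ lies in finitely many orbits of $\exp\fs$.

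Suppose that $(x,y)$ and $(xe^U,y)$ are $r_0$-close points of $K$, with $0\ne U\in\fs$. Write $\alpha\circ e^U-\alpha=Xu$, with $u$ smooth and $u(x)=0$. The diffeomorphism $\Theta(z)=\phi_{-u(z)}(ze^U)$ commutes with $\phi$ and sends $x$ to $xe^U$. Both points are generic, so $\Theta\times\mathrm{id}$ preserves $\nu$.

If $U\in\R X$, then $\Theta=\phi_D$ for some $D\neq0$, by minimality. This map is ergodic, so $\nu$ is the product, which we have excluded. Otherwise $\Theta^n(z)\in z\exp(nU+\R X)$ for all $n$. As $\exp\fs$ acts freely, each of its orbits is a countable union of wandering sets for $\Theta$. So almost every $\nu_y$ vanishes on all these orbits, which contradicts $\nu(K)>0$.

Thus each $K_y$ is $r_0$-separated, and $\nu_y$ has atoms. By ergodicity, $\nu_y$ is uniform on a finite set of constant cardinality.
\end{proof}

\section{Equivariance under the center}\label{sec:center}

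In this section and the next we work in setting (B).

\subsection{Matching of paths}

\begin{lemma}\label{lem:paths}
For every $\eta>0$ there are a set $K^*$ of positive measure and $T_0>0$ with the following property. Let $(x,y)\in K^*$ and $T\ge T_0$. For all $t\in[0,T]$ outside a set of measure $\eta T$, each $V\in\fa$ admits $V'\in\fa'$ with
\[
\|(V\alpha)^{x_t}-(V'\beta)^{y_t}\|_T\le\eta|V|,
\]
and the same holds with the roles of $M$ and $N$ exchanged.
\end{lemma}

\begin{proof}
By linearity and symmetry, it suffices to treat one unit vector $V$ on a set of almost full measure. Take $K$ from Proposition \ref{prop:match}, with a much smaller parameter, and cut it into finitely many pieces of diameter less than $r_0$. Apply the Lebesgue density theorem along $V$ to the projection of each piece to $M$. For almost every $(x,y)\in K$ and all large $T$, the same piece contains a point $(xe^{\theta V},\tilde y)$ with
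\[
\tfrac12T^{-1/2+3\eps/2}\le\theta\le T^{-1/2+3\eps/2}.
\]
By Corollary \ref{cor:bowen}, Proposition \ref{prop:match} applies to this pair, with $\delta\le C\theta$. By \eqref{eq:markov}, $\theta^{-1}W'(t)$ is within $O(1/T)$ of $\fa'$. Divide the conclusion of the proposition by $\theta^2$, and use Lemma \ref{lem:reg}(b), Chebyshev's inequality and Egorov's theorem.
\end{proof}

We may assume that the coordinates of $K^*$ lie in uniform sets for Lemma \ref{lem:reg}.

\begin{lemma}\label{lem:exact}
Let $\eta$ be small and then $r$ small. If $(x,y)$ and $(x\zeta,\tilde y)$ are $r$-close points of $K^*$, with $\zeta\in G_k$ small, then $\tilde y\in y\exp\fc'$.
\end{lemma}

\begin{proof}
The form $\Sigma$ is symmetric on real functions, and $\fc'$ acts skew-symmetrically. So for $V',V''\in\fa'$, with $V'$ small,
\[
\Sigma(V''\beta,\beta)=0,\qquad\Sigma\big((V'\beta)\circ e^{V'},\beta\big)=-[V'\beta]^2+O(|V'|^3).
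\]
Hence there is $\rho>0$, independent of $\eta$, such that
\begin{equation}\label{eq:curv}
\big[(V'\beta)\circ e^{V'}-V''\beta\big]\ge c|V'|^2\qquad\text{whenever }|V'|\le2\rho .
\end{equation}

Write $\tilde y=ye^{A}$ with $A\in\g'$ small, and suppose that $[X',A]\ne0$. Let $T$ be the first positive time with $|A(T)-A|=\rho$. Then $T\to\infty$ as $r\to0$. The polynomial $A(t)-A$ takes values in $\g_2'$. By Markov's inequality, it stays within $O(1/T)$ of $\fa'$ on $[0,T]$. On half of this interval its norm is at least $c\rho$.

Choose $t$ in this half such that Lemma \ref{lem:paths} applies at both points and the integrands in Lemma \ref{lem:reg}(b,c) are $o(1)$ for all four coordinates. Here $o(1)$ refers to $r\to0$. We have $A(t)=V'+o(1)$, with $V'\in\fa'$ and $c\rho/2\le|V'|\le2\rho$.

Apply Lemma \ref{lem:paths} first at $(x\zeta,\tilde y)$ and then at $(x,y)$. This gives $V\in\fa$ and $V''\in\fa'$, bounded by Lemma \ref{lem:reg}(b), such that
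\[
\big((V'\beta)\circ e^{V'}\big)^{y_t}\approx(V'\beta)^{\tilde y_t}\approx(V\alpha)^{x_t\zeta}\approx(V\alpha)^{x_t}\approx(V''\beta)^{y_t}.
\]
Each error is $O(\eta)+o(1)$ in $\|\cdot\|_T$. The first comparison uses Lemma \ref{lem:reg}(c), and the third uses that $\zeta$ is small and central. By Lemma \ref{lem:reg}(b), the left side of \eqref{eq:curv} is $O(\eta)+o(1)$. This is a contradiction if $\eta$ is much smaller than $\rho^2$.
\end{proof}

\subsection{A torus of symmetries}
By Theorem \ref{thm:finite}, $\nu$ is carried by a Borel set whose fibers over $M$ and over $N$ have bounded cardinality. Let $\Omega$ be the set of points which lie in that set at almost every time. It is strictly invariant, conull, and satisfies the same bounds. For almost every $x$, the fiber $\Omega_x$ is the set of atoms of $\nu_x$, and these have equal mass.

We reparametrize $\Phi$ by the nilflow time of the first coordinate:
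\[
\omega_t=(x_t,y_s),\qquad S_t\alpha(x)=S_s\beta(y),\qquad d(\omega,t):=s-t .
\]
This flow is ergodic for $\nu_0=\alpha^{-1}\nu$, which projects to $\mu$. The function $d$ is a cocycle, $t\mapsto s$ is uniformly bi-Lipschitz, and $|d(\omega,t)|\le C|t|^{1-\gamma}$ by \eqref{eq:GT}.

\begin{proposition}\label{prop:torus}
There is a torus $\cT$ of pairs $\zeta=(\zeta_1,\zeta_2)$ of central translations of $M$ and $N$ with the following properties. For each $\zeta\in\cT$ and almost every $(x,y)$, there is $u\in\R$ with $(x\zeta_1,y_u\zeta_2)\in\Omega$. For every non-zero $Z\in\g_k$, the Lie algebra of $\cT$ contains a vector $(Z,Z')$ with $0\neq Z'\in\fz'$.
\end{proposition}

\begin{proof}
Let $\mathbb T=G_k/(\Gamma\cap G_k)$, and let $\mathcal C$ be the quotient of $\exp\fc'$ by the closed central subgroup $(\Gamma'\cap\exp\fz')\exp\R X'$. The Lie group $\mathcal C$ acts freely on the set of $X'$-orbits. Let $\mathcal O(x)$ be the finite set of orbits meeting $\Omega_x$, so that $\mathcal O(x_t)=\mathcal O(x)$. Consider the Borel subgroup
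\[
\mathcal H=\{(\zeta,c)\in\mathbb T\times\mathcal C:\ \mathcal O(x\zeta)=\mathcal O(x)c\ \text{ for almost every }x\}.
\]

Fix $\zeta$. The set of $c$ which move the orbit of $y$ into $\mathcal O(x\zeta)$ is finite, and it is an invariant function of $\omega$. So it is almost surely constant. The cardinality of $\mathcal O(x)$ is also almost surely constant, so this set is exactly the fiber of $\mathcal H$ over $\zeta$.

For small $\zeta$ this fiber is non-empty. Indeed, take a piece of $K^*\cap\Omega$ of positive measure and small diameter. Its projection to $M$ meets its own translate by $\zeta$ in positive measure, and Lemma \ref{lem:exact} applies. Thus $\mathcal H\to\mathbb T$ is onto, with a finite kernel $F$.

The group $\mathcal H$ defines a measurable homomorphism from $\mathbb T$ to $N_{\mathcal C}(F)/F$, where $N_{\mathcal C}(F)$ is the normalizer. Such a homomorphism is continuous. So $\mathcal H$ is a compact Lie group, and its identity component $\cT$ is a torus covering $\mathbb T$. The quotient of $\mathcal C$ by the image of $\exp\fz'$ is simply connected and nilpotent, so it has no non-trivial compact subgroup. Hence the second coordinates of $\cT$ are central translations.

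Finally, suppose that $Z'=0$. For almost every $(x,y)$ and almost every $\theta$, some $(xe^{\theta Z},y_u)$ lies in $\Omega$. Flowing back, we see that the fiber of $\Omega$ over $y$ meets the orbit of $xe^{\theta Z}$. For small $\theta$ these orbits are distinct, which contradicts the finiteness of that fiber.
\end{proof}

\section{Comparison of the two times}\label{sec:clock}

\begin{proposition}\label{prop:clock}
The cocycle $d$ is a measurable coboundary.
\end{proposition}

Choose $Y\in\g_{k-1}\cap\fm$ with $Z=[X,Y]\ne0$. This is possible because $\g_{k-1}\subset\fm$ if $k\ge3$, while $\fs$ commutes with $X$ if $k=2$. Let $Z'$ be given by Proposition \ref{prop:torus}.

Take $K\subset\Omega$ as in Corollary \ref{cor:bowen}. Let $\tilde K$ be the set of $(x,y)$ such that, for at least half of the $\zeta\in\cT$, some point $(x\zeta_1,y_u\zeta_2)$ with $|u|\le C_0$ lies in $K$. The fibers of $\nu_0$ over $M$ are uniform on a fixed number of points. So Proposition \ref{prop:torus} gives $\nu_0(\tilde K)>9/10$, provided $\nu(K)$ is close to $1$ and $C_0$ is large. We also fix a partition of $N$ into finitely many cells of diameter less than $r_0$.

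The next lemma says that $d$ rarely becomes large without continuing to grow almost linearly.

\begin{lemma}\label{lem:pack}
There are $A,C,R_0>1$ such that the following holds with $B=A^{1-\gamma/2}$. For $R\ge R_0$ and $0<t^*\le L/A$, let $\mathcal B$ be the set of $\omega$ such that
\begin{itemize}
\item[(i)] $\omega,\omega_{t^*}\in\tilde K$ and $R\le|d(\omega,t^*)|\le2R$;
\item[(ii)] the set $I(\omega)=\{t\in[0,L]:\omega_t\in\tilde K,\ |d(\omega,t)|\le BR\}$ has measure at least $L/4$.
\end{itemize}
Then $\nu_0(\mathcal B)\le CR^{-1/5}$.
\end{lemma}

\begin{proof}
We take $A$ large, with $B\ge2$, and then $R_0$ large. The constants in the proof do not depend on $A$. Put $p=\nu_0(\mathcal B)$, $T=R^{3/4}$ and $\theta_0=R^{-9/8}$.

\emph{Choice of a pair.} By Fubini's theorem there are a point $x^0$ and a set $\mathcal I\subset[0,\theta_0]$, of measure at least $p\theta_0$, such that $\mathcal B$ contains a point $\omega^\theta$ over $x^0e^{\theta Y}$ for each $\theta\in\mathcal I$. We choose these points measurably.

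Given $(t,\zeta)\in\R\times\cT$, translate $\omega^\theta_t$ by $\zeta\exp(\theta t(Z,Z'))$. Its first coordinate becomes $x^0_t\zeta_1e^{\theta Y}$. If sliding the second coordinate by at most $C_0$ brings the point into $K$, we choose such a slide and \emph{color} $\theta$ by the cell containing the new second coordinate.

Choose $\zeta,\zeta^*,\zeta^{**}\in\cT$ and $t\in[0,L]$ uniformly and independently. For each $\theta\in\mathcal I$, with probability at least $1/32$ we have $t\in I(\omega^\theta)$ and $\theta$ is colored at all three of $(0,\zeta)$, $(t^*,\zeta^*)$ and $(t,\zeta^{**})$. By Cauchy--Schwarz, two independent uniform elements of $\mathcal I$ both have this property, with the same three colors, with probability at least some $c_1>0$. The constant $c_1$ depends only on the number of cells. Pairs at distance at most $c_1p\theta_0/4$ have probability at most $c_1/2$.

We thus obtain $\omega=(x,y)$ and $\tilde\omega=(xe^{\theta Y},\tilde y)$ in $\mathcal B$, with
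\begin{equation}\label{eq:theta}
c_1p\theta_0/4\le|\theta|\le\theta_0 .
\end{equation}
We also obtain a set $E\subset[0,L]$ of measure at least $c_1L/2$, containing $0$ and $t^*$. At every $t\in E$, both cocycles are bounded by $BR$, and the two points have the same color for some $\zeta$.

\emph{Relative position at times in $E$.} At such a time we have two $r_0$-close points of $K$ whose first coordinates differ by $e^{\theta Y}$. Since $|\theta Y|_T\le CT^{-1/2}$, we can apply \eqref{eq:bowen}. Put $s=t+d(\omega,t)$, and absorb all slides along $X'$ into the $\fs'$-component. We get
\begin{equation}\label{eq:rel}
\tilde y_s\,e^{\theta tZ'}=y_s\,e^{W_t}e^{U_t},\qquad W_t\in\fm',\quad U_t\in\fs' .
\end{equation}
By \eqref{eq:markov} and $\eps<1/40$,
\[
|W_t|\le CR^{-1/3},\qquad|[X',W_t]|\le CR^{-13/12}.
\]
Moreover $|U_t|\le CBR$, and $U_t$ is within $Cr_0$ of $\R X'$.

Project \eqref{eq:rel} to the torus $N/\exp\fr'$, on which $Z'$ acts trivially. It follows that
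\[
\xi=(W_t+U_t)-(W_0+U_0)\bmod\fr'
\]
is a lattice vector. It lies within distance $1$ of $\R X'$ and satisfies $|\xi|\le CBR$ and $|[X',\xi]|\le CR^{-13/12}$. Since $13/12>21/20$, condition (D2) gives $\xi=0$ for large $R$. Then $U_t-U_0\in\fm'\cap\fs'=0$. With $\hat y=\tilde ye^{-U_0}$, equation \eqref{eq:rel} becomes
\begin{equation}\label{eq:key}
\hat y\,e^{s(X'+\theta Z')}=y_s\exp\big(W_t+\theta\,d(\omega,t)Z'\big),\qquad t\in E.
\end{equation}

\emph{A single polynomial.} The displacement in \eqref{eq:key} has norm at most
\[
\varrho=C(R^{-1/3}+|\theta|BR),
\]
which tends to $0$ as $R\to\infty$. The corresponding times $s$ fill a proportion at least $c_2>0$ of $I=[0,L+d(\omega,L)]$.

Fix $r_1$ smaller than the injectivity radius of $N$. Consider the set of $s\in I$ for which $\hat ye^{s(X'+\theta Z')}=y_se^{P}$ with $|P|<r_1$. On each of its components, $P$ is a polynomial in $s$ of degree at most the step $k'$ of $N$. If the component is not all of $I$, then $|P|$ reaches $r_1$ at an endpoint. By the Remez inequality, the part of that component where $|P|\le\varrho$ then has relative measure at most $C(\varrho/r_1)^{1/k'}$. For large $R$ this is less than $c_2$. So there is only one component, and it equals $I$.

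A second use of the Remez inequality gives $\max_I|P|\le C\varrho$. Let $s^*$ be the time corresponding to $t^*$. Since $s^*\le C|I|/A$, Markov's inequality and \eqref{eq:key} yield
\[
|\theta|R\,|Z'|-CR^{-1/3}\le|P(s^*)-P(0)|\le\frac CA\big(R^{-1/3}+|\theta|BR\big).
\]
As $B/A=A^{-\gamma/2}$, we can fix $A$ so large that the last term is absorbed on the left. Then $|\theta|\le CR^{-4/3}$, and \eqref{eq:theta} gives $p\le CR^{-5/24}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:clock}]
Let $\hat K$ be the set of $\omega\in\tilde K$ which spend at least three quarters of every time interval $[0,L]$ in $\tilde K$. By the maximal ergodic theorem, $\nu_0(\hat K)>0$. Let $\Lambda(\omega,L)$ be the smallest median of $|d(\omega,\cdot)|$ on $[0,L]$.

Suppose that $\omega\in\hat K$, $\Lambda(\omega,L)\ge R$ and $\Lambda(\omega,AL)<BR$. For at least a quarter of the times $t^*\le L$, the point $\omega$ belongs to the set $\mathcal B$ with parameters $(2^jR,t^*,AL)$, for some $j\ge0$. By Lemma \ref{lem:pack} and Fubini's theorem, such $\omega$ have measure at most $CR^{-1/5}$.

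Apply this with $(B^iR,A^iL)$ for all $i\geq0$. For large $i$ we have $\Lambda(\omega,A^iL)\le C(A^iL)^{1-\gamma}<B^iR$. Summing the geometric series, we obtain
\[
\nu_0\{\omega\in\hat K:\Lambda(\omega,L)\ge R\}\le CR^{-1/5}\qquad\text{for all }L .
\]
Hence, for a fixed large $R$, the time averages of $\nu_0\{|d(\cdot,t)|\le R\}$ stay bounded away from zero.

By the mean ergodic theorem, the skew product $(\omega,r)\mapsto(\omega_t,r+d(\omega,t))$ on $\Omega\times\R$ has a non-zero invariant function $h\in L^2$. By ergodicity, the measures $|h(\omega,r)|^2dr$ have constant positive mass. Their smallest median $u(\omega)$ satisfies $d(\omega,t)=u(\omega_t)-u(\omega)$.
\end{proof}

\section{Final arguments}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \S\ref{sec:reduced}, we may assume that $\alpha$ and $\beta$ are pulled back from quotients $\bar M$ and $\bar N$, each of which is a point or carries a reduced time-change. Recall that every ergodic invariant measure of a nilflow is the Haar measure of a minimal subnilmanifold \cite{Le,Ra4}. This proves the theorem when both quotients are points.

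Otherwise, the product of the two time-changes is ergodic, by Proposition \ref{prop:mix}. Let $\bar\nu$ be the projection of the joining $\nu$ to $\bar M\times\bar N$. The product flow on $M\times N$ is an iterated toral extension of the one on $\bar M\times\bar N$. By Furstenberg's lemma \cite{Fu}, if the Haar lift of an invariant measure to a compact group extension is ergodic, then it is the only invariant lift. So if $\bar\nu$ is the product, then so is $\nu$.

In the remaining case, Proposition \ref{prop:clock} applies to $\bar\nu$. Pulling back, we get $d(\omega,t)=u(\omega_t)-u(\omega)$ on the original joining. The map $\Psi(x,y)=(x,y_{-u(\omega)})$ intertwines $\omega\mapsto\omega_t$ with the nilflow of $(X,X')$. Hence $\Psi_*\nu_0=\mu_\cL$ for a minimal subnilmanifold $\cL$.

Define $w_0(\omega)$ by $y=\psi^\beta_{w_0(\omega)}(y_{-u(\omega)})$, and put $h(x,y)=\alpha(x)-\beta(y)$. Then
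\[
w_0(\omega_t)-w_0(\omega)=S_th(\Psi\omega).
\]
So the ergodic integrals of $h$ on $\cL$ are bounded in probability.

The function $h$ descends to the projection $\bar\cL\subset\bar M\times\bar N$. By Theorem \ref{thm:finite}, $\bar\cL$ is a finite cover of $\bar M$, so its nilflow is typical. Proposition \ref{prop:level} gives a smooth solution $w$ of \eqref{eq:alg}. The function $w_0-w\circ\Psi$ is invariant, and after adding a constant to $w$ it vanishes. Then $\Xi\circ\Psi$ is the identity almost everywhere, and $\nu=\Xi_*(\alpha\mu_\cL)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:iso}]
The graph of a factor map carries an ergodic joining which is not the product, and which is therefore algebraic. We check that $\Xi$ is injective on $\cL$. Two points with the same image have the form $(x,y)$ and $(x,y_u)$. By minimality, $\cL$ is then invariant under translation of the second coordinate by $e^{uX'}$. The function
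\[
w(x,y_u)-w(x,y)+S_u\beta(y)
\]
is invariant, so it equals its mean $u$. It vanishes at the given point, so $u=0$.

Since the joining is a graph, the fibers of $\cL\to M$ are single points. Thus $\cL$ is the graph of an affine map $\mathcal A$, and the formula follows. For an isomorphism, apply this to the inverse as well.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mob}]
The two rescalings are the time-changes by $\alpha$ of the typical vectors $pX$ and $qX$. Suppose they have an ergodic joining other than the product. By the proof of Theorem \ref{thm:main}, we may assume that $\alpha$ is reduced. Then $\cL$ is a finite cover of both factors, so its Lie algebra is the graph of an automorphism of $\g$ sending $pX$ to $qX$.

On the toral factor this automorphism is rational and has $X^{Ab}$ as an eigenvector. By Definition \ref{def:typical}, it is the scalar $q/p$ there. It therefore acts on $\g_k$ by $\lambda=(q/p)^k$. Let $\mathcal V$ be the set of $v$ for which the component of $\alpha$ in $H_{k,v}$ has non-zero seminorm. This is a non-empty set of non-zero lattice vectors. Decomposing \eqref{eq:alg} under the central vectors $(Z,\lambda Z)$ gives $\mathcal V=\lambda\mathcal V$. Considering a shortest vector, we get $\lambda=1$, so $p=q$.

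Now let $t\neq0$, and let $p\neq q$ be primes. Take an invariant probability measure of $\phi^\alpha_{pt}\times\phi^\alpha_{qt}$, and average it over one period of the flow $(\phi^\alpha_{pu}\times\phi^\alpha_{qu})_{u\in\R}$. The result is a joining, hence $m\otimes m$. By mixing, $m\otimes m$ is ergodic for the map, so the original measure is $m\otimes m$ too. The map is thus uniquely ergodic, and the criterion of K\'atai \cite{Ka} and Bourgain, Sarnak and Ziegler \cite{BSZ} gives M\"obius orthogonality. The case $t=0$ is the prime number theorem. If $\alpha$ is trivial, $\phi^\alpha$ is smoothly conjugate to a nilflow, and \cite{GT2} applies.
\end{proof}

\end{document}
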